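\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{D}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathfrak P}
\newcommand{\g}{\mathfrak g}
\newcommand{\UU}{\mathbf U}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\Hl}{H^1_{\rm loc}(G_n,\E[p^n])}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{On the minimal set for counterexamples to the local-global principle over number fields}
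\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the local-global principle for divisibility by $p^n$ holds for every elliptic curve over every number field of degree $d$, provided that $p>Cd^{2/3}$. The constant $C$ is absolute and effective. In the same range, Cassels' question on the divisibility of the Tate--Shafarevich group has a positive answer. An example shows that the vanishing of the local cohomology alone cannot give such a bound.
\end{abstract}

\section{Introduction}

Let $\E$ be an elliptic curve over a number field $k$ of degree $d$. The \emph{local-global principle holds for divisibility by $p^n$} if every point of $\E(k)$ which lies in $p^n\E(k_v)$ for almost all places $v$ lies in $p^n\E(k)$. Let $S_k$ be the set of primes $p$ for which it fails for some $n$ and some $\E/k$. Paladino, Ranieri and Viada \cite{PRV2} proved that $S_\Q\subseteq\{2,3\}$, and equality holds by \cite{DZ2} and \cite{Cre}. For general $k$, the best published bound that we know for the elements of $S_k$ is $(3^{d/2}+1)^2$, see \cite{PRV} and \cite{CS}. Creutz and Lu \cite{CL} showed that a prime $p\ge17$ with $p>2d+1$ has at most finitely many counterexamples in degree $d$, and they expected that for most such primes, if not all, there are none. We prove a sublinear bound with no exceptions.

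\begin{thm}\label{bound}
There is an effectively computable absolute constant $C$ such that, for every elliptic curve over a number field of degree $d$, every prime $p>Cd^{2/3}$ and every $n\ge1$, the local-global principle holds for divisibility by $p^n$.
\end{thm}

Put $G_n=\Gal(k(\E[p^n])/k)$. The local cohomology $\Hl$ is the group of classes that vanish on every cyclic subgroup of $G_n$. By inflation we view it inside $H^1(k,\E[p^n])$.

\medskip
\noindent{\bf Cohomological Criterion} (Dvornicich and Zannier \cite{DZ}): {\it A class of $H^1(k,\E[p^n])$ which is trivial at almost all places belongs to $\Hl$. In particular, the Kummer class of a counterexample is a non-zero element of $\Hl$.}
\medskip

The main theorem of \cite{PRV2} is the following.

\begin{thm}[Paladino, Ranieri and Viada]
Let $k\not\supseteq\Q(\zeta_p+\overline{\zeta_p})$. If the principle fails for $p^n$, then $\E(k)$ has a point of order $p$, $k(\E[p])=k(\zeta_p)$, and the $k$-isogeny class of $\E$ contains a cyclic $k$-isogeny of degree $p^3$.
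\end{thm}

Its group-theoretic side was refined in \cite{Ran} and \cite{AP}. We replace all the conditions on the curve and on the field by one inequality.

\begin{thm}[Main Theorem]\label{main}
There is an effectively computable absolute constant $C$ with the following property. Let $\E$ be an elliptic curve over a number field $k$ of degree $d$, let $p>Cd^{2/3}$ be a prime and let $n\ge1$. Then:
\begin{enumerate}
\item $\Hl=0$, unless $k$ contains $\Q(\zeta_p+\overline{\zeta_p})$ and $\E$ has potentially supersingular reduction at every place above $p$;
\item in all cases, $\Hl$ meets the $p^n$-Selmer group of $\E/k$ trivially.
\end{enumerate}
\end{thm}

Kummer classes belong to the Selmer group, so Theorem \ref{bound} follows. Moreover, no non-zero class of $H^1(k,\E[p^n])$ is trivial at all places. By \cite[Theorem 2.1]{Cre} this answers Cassels' question in our range.

\begin{cor}
If $p>Cd^{2/3}$, the Tate--Shafarevich group of $\E/k$ is contained in $p^nH^1(k,\E)$ for every $n$.
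\end{cor}

We have not computed $C$, and we do not claim that $2/3$ is the best exponent in Theorem \ref{bound}. In the last section we see that the exception in part 1 really occurs, however large $C$ is.

A non-trivial local cohomology gives a point of small degree on a modular curve of level $p^2$. By Kato's theorem, the sum of its conjugates is killed by a series of Hecke operators that represents the central $L$-value. We show that this is incompatible with the N\'eron--Tate heights of the Hecke translates. Several ideas are borrowed. The use of factors of analytic rank zero goes back to Mazur and Merel \cite{Mer}. Lemma \ref{mumford} is a uniform version of Mumford's inequality \cite{Mum}. Generating series of heights of Hecke translates are those of Gross and Zagier, see \cite{YZZ}. We use the Frobenius as Dobrowolski \cite{Dob} did, and we mollify a first moment as in \cite{IS}. The key estimate is Lemma \ref{key}, in which the functional equation and the scalar multiples of an isogeny turn Mumford's one-sided inequality into a two-sided bound.

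\section{Previous results and notations}

From now on $p$ exceeds a suitable absolute constant. All implied constants are absolute and effective, and $o(1)$ refers to $p\to\infty$. Let $G\subseteq\GL(T_p\E)$ be the image of $\Gal(\overline k/k)$.

\begin{lem}[{\cite[Proposition 4]{Ran}}]\label{ranieri}
If $\Hl\ne0$, then either $G_1$ is generated, in a suitable basis, by $\diag(1,\lambda)$ with $\lambda$ of order at least $3$, or $|G_1|\in\{1,2,3,6,p,2p\}$.
\end{lem}

Let $M=M_2(\Z_p)$, with matrix units $e_{ij}$, and let
\[
\I=\begin{pmatrix}\Z_p&\Z_p\\ p\Z_p&\Z_p\end{pmatrix},\qquad
\PP=\begin{pmatrix}p\Z_p&\Z_p\\ p\Z_p&p\Z_p\end{pmatrix},\qquad \PP^2=p\I .
\]
Each $\PP^i/\PP^{i+1}$ is a plane over $\F_p$. Its coordinates are the two diagonal entries for even $i$, and the other two entries for odd $i$. An element generates the $\I$-module $\PP^i$ exactly when its class lies on neither axis. We write $L^*$ for the dual of a lattice $L$ under the trace form, so that $(\PP^i)^*=\PP^{-1-i}$. Let $\Omega=\{\diag(1,\zeta):\zeta^{p-1}=1\}$.

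\begin{D}
The curve $\E/k$ has type I, II or III if, in some basis of $T_p\E\otimes\Q_p$, the group $G$ is contained in a group $U$ of the corresponding form:
\begin{enumerate}
\item[I.] $U=1+L$, with $L=pM$;
\item[II.] $U=1+L$, with $L=\Z_p\Pi+\PP^2$ and $\Pi$ a generator of $\PP$;
\item[III.] $U=\Omega\,(1+L)$, with $L$ a lattice such that $\PP^3\subsetneq L\subsetneq\PP^2$.
\end{enumerate}
\end{D}

For $p>9$, the logarithm maps the closed subgroups of a pro-$p$ Sylow subgroup of $\GL_3(\Z_p)$ to Lie algebras over $\Z_p$, preserving indices (Lazard's correspondence, see \cite[Theorems A and B]{GK}). Let $G^+\subseteq G\cap(1+\PP)$ be a closed subgroup, in a basis of $T_p\E$. Put $\g=\log G^+$, and let $Z$ be a cocycle of $G^+$ in $\E[p^n]$. Applying the correspondence to the group of matrices $\left(\begin{smallmatrix}\sigma&t\\0&1\end{smallmatrix}\right)$ with $t\equiv Z_\sigma \bmod p^n$, we find that
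\[
f(A)=\frac{A}{e^A-1}\,Z_{\exp A}\qquad(A\in\g)
\]
is $\Z_p$-linear and satisfies $f([A,A'])=Af(A')-A'f(A)$. The cocycle $Z$ is the coboundary of $t$ exactly when $f(A)=At$ for all $A$. The local conditions say that $f(A)\in A\,\E[p^n]$ for all $A$.

If $\E$ has no complex multiplication, let $k_0\subseteq k$ be the fixed field of the group of those $\sigma\in\Gal(\overline\Q/\Q)$ for which $\E^\sigma$ is isogenous to $\E$ over $\overline\Q$. Put $d_0=[k_0:\Q]$. For such a $\sigma$, let $w_\sigma$ be the prime-to-$p$ part of the degree of a cyclic isogeny $\E\to\E^\sigma$.

\begin{lem}[Elkies \cite{Elk}]\label{elkies}
Let $\E/k$ be non-CM.
\begin{enumerate}
\item There is a curve $\E_*$, $k$-isogenous to $\E$, such that $k_*=k_0(j(\E_*))$ is a compositum of quadratic extensions of $k_0$.
\item After a $k$-isogeny of degree prime to $p$, each $w_\sigma$ is squarefree and determines the prime-to-$p$ part of the kernel of $\E\to\E^\sigma$. Modulo squares, the $w_\sigma$ form a group $W$ of order at most $d$.
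\end{enumerate}
\end{lem}

\begin{proof}
The group $\Gal(\overline\Q/k_0)$ acts on the tree of lattice classes of $T_\ell\E\otimes\Q_\ell$. The orbit of $[T_\ell\E]$ is finite, and it is a single point for almost all $\ell$. Its centre is a vertex or an edge. The vertex of the centre nearest to $[T_\ell\E]$ is fixed by $\Gal(\overline\Q/k)$, and its orbit consists of one vertex or of two adjacent ones. Move to this vertex for all $\ell$ to get 1, and for all $\ell\ne p$ to get 2.
\end{proof}

Suppose that $d\le p^2$. Then $W$ has rank $r\le3\log p$. By Gaussian elimination there are $r$ primes such that an element of $W$ is determined by which of them divide it. Put $z_0=\log p/\log\log p$. The reciprocals of any $r$ distinct primes greater than $z_0$ add up to $o(1)$: use Mertens' theorem up to $\log p\log\log p$ and the trivial bound beyond. With $\tau$ the divisor function, we get
\begin{equation}\label{W}
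\sum_{w\in W}w^{-1/2}\le e^{2\sqrt r}=p^{o(1)},\qquad
\sum_{\substack{w\in W\\ \ell\mid w\Rightarrow \ell>z_0}}\frac{\tau(w)}{w}=1+o(1).
\end{equation}

\section{Structure of the proof of the Main Theorem}

The proof rests on three propositions. The first two are proved in section \ref{secloc} and the third in section \ref{secmain}.

\begin{pro}\label{proA}
Suppose that $\Hl\ne0$ and that $G_1=\la\diag(1,\lambda)\ra$ has order at least $3$. Let $G^+$ be the kernel of $G\to G_1$. Take a basis in which a lift $\rho\in G$ of the generator, of the same order, is diagonal. Then $\log G^+=\mathfrak t\oplus\mathfrak be_{12}\oplus\mathfrak ce_{21}$, with $\mathfrak t$ diagonal and $\mathfrak{bc}\subseteq p^3\Z_p$. No element of $G^+$ has eigenvalues $1$ and $1+p$. The curve is non-CM and of type III.
\end{pro}

\begin{pro}\label{proB}
Suppose that $\Hl\ne0$, that $G$ is a pro-$p$ group and that $\E/k$ is not of type I. Then it is of type II in a basis of $T_p\E$, with $G\not\subseteq1+\PP^2$. If moreover $6d<p(p-1)$ and $\E$ is potentially supersingular at some $v\mid p$, then no non-zero class of $\Hl$ is in the Selmer group.
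\end{pro}

\begin{pro}\label{proC}
There is an effective absolute constant $c>0$ such that no non-CM curve $\E/k$ with $d\le cp^{3/2}$ is of type I, and no non-CM curve with $d\le cp^{3/2}$ and $d/d_0\le cp^{1/2}$ is of type II or III.
\end{pro}

\begin{cor}\label{corI}
No elliptic curve is of type I over a field of degree $d\le cp^{3/2}$.
\end{cor}

\begin{proof}
If $\E$ is of type I, an isogenous curve has all its $p$-torsion defined over $k$. If that curve has CM by an order $\mathcal O$, then $(p-1)^2\le|(\mathcal O/p)^\times|\le6d$ by \cite[Corollary 1.5]{BC}. The non-CM case is in Proposition \ref{proC}.
\end{proof}

\noindent{\bf Conclusion of the proof of Theorem \ref{main}.}
Suppose that $\Hl\ne0$. We prove that $p$ divides $|G_1|$, that $\E$ is potentially supersingular at all $v\mid p$, and that part 2 holds. This suffices: by Lemma \ref{ranieri} we then have $|G_1|\in\{p,2p\}$, and so $k\supseteq\Q(\zeta_p+\overline{\zeta_p})$.

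To prove these three statements we may enlarge $k$ by degree at most $12$, because restriction is then injective. In the non-CM case, choose a model $\E_0$ of $\E_*$ over $k_*$, and make a quadratic extension so that $\E$ is $k$-isogenous to $\E_0$. By Lemma \ref{ranieri}, either Proposition \ref{proA} applies, or $G$ becomes a pro-$p$ group after an extension of degree at most $6$. If $C$ is large, we still have $d\le cp^{3/2}/50$. In the pro-$p$ case $\E$ is of type II, by Corollary \ref{corI} and Proposition \ref{proB}. If it is also potentially supersingular at all $v\mid p$, we are done.

Two cases remain: type III, where we fix any $v\mid p$, and type II with a place $v\mid p$ that is not potentially supersingular. In the latter case too $\E$ is non-CM. Indeed an element of $G$ generates a ramified quadratic extension of $\Q_p$, so $p$ would ramify in the CM field and the reduction would be supersingular. We show that $d_0\ge p/50$, which contradicts Proposition \ref{proC}.

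Let $\GG\supseteq G$ be the image of $\Gal(\overline\Q/k_*)$ on $T_p\E_0\otimes\Q_p$. The index $[\GG:G]$ divides $d$. As $G\cap\SL_2$ is a pro-$p$ group and $d<p^2-1$, the group $\GG$ does not contain $\SL(T_p\E_0)$. Hence its reduction does not contain $\SL_2(\F_p)$ \cite[IV.3.4]{Ser2}, and by \cite[Proposition 15]{Ser} its pro-$p$ Sylow subgroup $\GG^+$ is normal.

We claim that $\GG^+$ equals the Sylow subgroup $G^+$ of $G$. In type II, $p-1$ divides $d$, so $p\nmid d$ and the claim is clear. In type III the only alternative is $[\GG^+:G^+]=p$. Being stable under $\rho$, the lattice $\log\GG^+$ is then of the form $\mathfrak t'\oplus\mathfrak b'e_{12}\oplus\mathfrak c'e_{21}$, with $\mathfrak t'\subseteq pM$ and $\mathfrak b'\mathfrak c'\subseteq p^2\Z_p$. So $\E_0$ is of type I over the fixed field of $\GG^+$. This field has degree at most $d$, because $[G:G^+]<p$. That contradicts Corollary \ref{corI}.

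Now suppose that $d_0<p/50$. The ramification index of $k_*/k_0$ at $v$ is at most $2$. Hence $\E_0$ is semistable over an extension $F$ of $k_{*,v}$ with absolute ramification index $e\le12d_0<(p-1)/3$. The wild inertia of $F$ acts through $\GG^+=G^+$.

Assume that the reduction is ordinary or multiplicative. Then inertia acts with eigenvalues $1$ and $\chi$, where the cyclotomic character $\chi$ has image of index at most $e$ in $\Z_p^\times$. In type III we get an element of $G^+$ with eigenvalues $1$ and $1+p$, against Proposition \ref{proA}. In type II we get $\theta\in\GG$ with eigenvalues $1$ and $u\not\equiv\pm1\bmod p$. It normalizes $G$, which fixes exactly two adjacent lattice classes. As $\det\theta$ is a unit, $\theta\in\I^\times$. Conjugation by $\theta$ has distinct eigenvalues $u^{\pm1}$ on the axes of $\PP/\PP^2$. So it cannot preserve the image of $G$, which is a third line.

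Assume that the reduction is supersingular, so that the type is III. The group $G^+\subseteq1+\PP^2$ fixes a path of length $3$ in the tree. It also fixes $[T_p\E_0]$, hence a vertex at distance $2$ from it. Thus some $Q\in\E_0$ of order $p^2$ has at most $p$ conjugates under wild inertia. Normalize the valuation on $F$, and take valuations of points in the formal group. By the Newton polygon of $[p]$, we have $v(pQ)=a/b$ with integers $0<a\le e$ and $b\ge p-1$. In particular $v(pQ)<1$, and so $v(Q)=a/(bp^2)$. Since $p\nmid a$, the ramification index of $F(Q)/F$ is divisible by $p^2$, a contradiction. \qed

\section{Structure of the local cohomology}\label{secloc}

The first proof is a variant of the computations in \cite{PRV2} and \cite{AP}.

\begin{proof}[Proof of Proposition \ref{proA}]
Write $\rho=\diag(1,\lambda)$. The decomposition of $\g=\log G^+$ is the one into eigenspaces of $\rho$, with eigenvalues $1,\lambda^{-1},\lambda$, which are distinct modulo $p$. Represent a non-zero class by a cocycle with $Z_\rho=0$. Then $f$ commutes with $\rho$. So $f(\mathfrak be_{12})=0$, and $f(\mathfrak t)$ lies on the first axis. Let $\mathfrak a$ be the ideal of first entries of $\mathfrak t$, and take $A_1\in\mathfrak t$ whose first entry generates $\mathfrak a$. Subtracting the coboundary of a vector on the first axis, we arrange that $f(A_1)=0$. The local conditions then give $f(\mathfrak t)=0$, and $f(ce_{21})=(0,c\beta)$ for all $c\in\mathfrak c$ and some $\beta$. As the class is not zero, $\mathfrak c\beta\ne0$ and $\mathfrak a\beta\ne0$. In particular $G$ contains a non-trivial unipotent element, and $\E$ is non-CM.

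We claim that no $\diag(a,a')\in\mathfrak t$ satisfies both $(a)=\mathfrak a$ and $aa'\in\mathfrak{bc}$. Otherwise write $aa'=bc$, with $b\in\mathfrak b$ and $(c)=\mathfrak c$. One row of $A=\left(\begin{smallmatrix}a&b\\c&a'\end{smallmatrix}\right)\in\g$ is a multiple of the other, and $(0,c\beta)=f(A)\in A\,\E[p^n]$. This gives $c\beta=0$ if $a\mid c$, and $a\beta=0$ if $c\mid a$. The claim follows, and it implies that $\mathfrak{bc}\subseteq p^3\Z_p$.

Suppose that some $A\in\g$ has $\det A=0$ and $\tr A\notin p^2\Z_p$. Its diagonal part $\diag(a,a')$ satisfies $aa'\in\mathfrak{bc}$. By the claim $a\in p\mathfrak a$, and so $(a')=p\Z_p$. Subtracting from $A_1$ a multiple of $\diag(a,a')$, we can make its second entry zero, against the claim. This proves the statement on eigenvalues. It also shows that $pe_{11}\notin\mathfrak t$, so the image of $\mathfrak t$ in $\PP^2/\PP^3$ lies in a line. After rescaling a basis vector we have $\mathfrak be_{12}+\mathfrak ce_{21}\subseteq\PP^3$. Hence the type is III.
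\end{proof}

\begin{lem}\label{pencil}
Let $f$ satisfy the local conditions. If $A\in\g$ generates $\PP^i$, and $A'\in\g\cap\PP^i$ is not in $\Z_pA+\PP^{i+1}$, then $f(A')=A'A^{-1}f(A)$.
\end{lem}

\begin{proof}
The eigenvalues $\lambda_1,\lambda_2$ of $A^{-1}A'\in\I$ are distinct modulo $p$. So the kernels of the two matrices $A'-\lambda_sA$ are complementary summands of $T_p\E$. The local conditions for these two matrices can therefore be solved by one vector $t$. By linearity, $f(A)=At$ and $f(A')=A't$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proB}]
Choose a basis $e_1,e_2$ of $T_p\E$ with $G\subseteq1+\PP$. The image of $\g=\log G$ in $\PP/\PP^2$ is not contained in an axis, since the type is not I. So some $A_0\in\g$ generates $\PP$. Represent a non-zero class by $f$ with $f(A_0)=0$. By Lemma \ref{pencil}, $f$ vanishes outside $\Z_pA_0+\PP^2$. As $f\ne0$, we get $\g\subseteq\Z_pA_0+\PP^2$. This is the first statement.

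Let $F/k_v$ be an extension of degree at most $6$ over which $\E$ has good supersingular reduction. Normalize $v$ on $F$, and put $e=v(p)<p(p-1)$. The point $P=e_1/p$ is rational. Let $\phi\colon\E\to\E'$ have kernel $\la P\ra$. The kernel of $\widehat\phi$ is also generated by a rational point $P'$. On the formal groups, each of the two isogenies is a unit times $\prod(T-t)$, where $t$ runs over its kernel. Comparing linear terms gives $(p-1)(v(P)+v(P'))=e$, so $v(P)<p$.

Let $R$ be an $F$-point of the formal group of $\E'$. Then $v(\widehat\phi R)\ge p$, so $P+\widehat\phi R$ has valuation $v(P)$. Taking a preimage under either isogeny divides a valuation smaller than $p$ by $p$. Hence the $p$-division points of $P+\widehat\phi R$ have valuation $v(P)/p^2$, and
\begin{equation}\label{trans}
\text{the $p^2$ division points of $P+\widehat\phi R$ are conjugate over $F$.}
\end{equation}

For $A\in\PP^2$ put $a(A)=A_{11}/p\bmod p$, and let $P_1=e_1/p^2$. For $A\in\g$, the point $(e^A-1)P_1$ lies in $\la P\ra$ only if $A\in\PP^2$, and then it equals $a(A)P$. By \eqref{trans} with $R=0$, the form $a$ is not zero on $\g\cap\PP^2$. Exchanging $\E$ and $\E'$, the same holds for the other diagonal entry. So some $A_1\in\g$ generates $\PP^2$. Put $t=f(A_1)$.

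Let $A\in\g\cap\PP^i$, with $i\ge3$. One of $p^rA_0$, $p^rA_1$ generates $\PP^i$, for some $r\ge1$. Either Lemma \ref{pencil} gives $f(A)\in p\I t$, or we can subtract a multiple of this generator and pass to $\PP^{i+1}$. Since $f$ vanishes on $\g\cap\PP^{2n}$, we obtain $f(\g\cap\PP^3)\subseteq\PP^2t$. In particular $A_0t=f([A_0,A_1])\in\PP^2t$. By Nakayama's lemma $\PP t=0$, that is, $t\in\la P\ra$. Thus $f$ vanishes on $\g\cap\PP^3$, and Lemma \ref{pencil} gives $f(A)=\alpha\,a(A)P$ on $\g\cap\PP^2$, for some $\alpha\in\F_p$. As $f\ne0$, we have $\alpha\ne0$. Also $Z_{\exp A}=f(A)\in\la P\ra$ for all $A\in\g$.

Suppose that the class is in the Selmer group. Then $Z_\sigma=\sigma R_1-R_1$ on $\Gal(\overline F/F)$ for some $R_1\in\E(\overline F)$, and $R=\phi(R_1)\in\E'(F)$. The formal group has index prime to $p$ in $\E'(F)$. Multiplying the class by a suitable integer, we may assume that $R$ lies in the formal group and that $\alpha=-1$. Then no $\sigma$ sends $P_1+R_1$ to $P_1+R_1+P$. This contradicts \eqref{trans}.
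\end{proof}

\section{Heights on modular curves}

The exponent $n$ plays no further role, and we reuse the letter. Let $U\subseteq\GL_2(\Z_p)$ be a subgroup containing $1+p^3M$ but not $-1$. Let $X_U/\Q$ be the compactified modular curve and $J_U={\rm Pic}^0X_U$. The geometric components of $X_U$ are indexed by $\Z_p^\times/\det U$. Let $V$ be the degree of $j$ on a component.

To a point $x$ we attach the class of $x-V^{-1}j^*(a)$ in $J_U(\overline\Q)\otimes\Q$, the fibre being taken on the component of $x$. By the Manin--Drinfeld theorem this is the class of $x$ minus a cusp, so it is compatible with Hecke correspondences. We write $\la x,y\ra$ for the N\'eron--Tate pairing of these classes, and $h(x)$ for the Weil height of $j(x)$. Points on different components are orthogonal.

Fix a component. Sums over places carry the usual weights of absolute heights. Let $\mu_v$ be the Fubini--Study probability measure on $\mathbb P^1$ if $v\mid\infty$, and the Dirac mass at the Gauss point otherwise. Let $g^0_v$ and $g_v$ be the Green functions of mean zero for $\mu_v$ and for $V^{-1}j^*\mu_v$. At finite places we use potential theory on Berkovich curves \cite{Thu}. For $v\nmid p\infty$ the curve has good reduction, and $g_v\ge0$ is the local intersection number. The sum of $g_v(x,\cdot)$ over $j^*(a)$ is $g_v^0(j(x),a)$, and $\sum_vg_v^0(a,b)=h(a)+h(b)+O(1)$. So N\'eron's decomposition of the pairing gives
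\begin{equation}\label{neron}
\la x,y\ra=\frac{h(x)+h(y)+O(1)}V-\sum_vg_v(x,y)\qquad(x\ne y).
\end{equation}

\begin{lem}\label{mumford}
For $v\mid p\infty$ we have $g_v\ge-O(V^{-1}\log p)$. Hence there is an absolute constant $C_1$ such that, for distinct points $x,y$ on one component,
\[
\la x,y\ra\le\frac{h(x)+h(y)+C_1\log p}V-\sum_{v\nmid p\infty}g_v(x,y).
\]
\end{lem}

\begin{proof}
Summing over fibres, we may assume that $U=1+p^3M$, so $V\asymp p^9$.

Let $v\mid\infty$, and let $\mathcal K_t\ge0$ be the heat kernel for the measure $j^*\mu_v$. Then $g_v=2\pi\int_0^\infty(\mathcal K_t-V^{-1})\,dt$. The sum of $\mathcal K_1$ over a fibre is the heat kernel of the sphere, so $\mathcal K_1\ll1$. On the $j$-line, $\mu_v$ is at most a constant times the hyperbolic measure. By the variational principle and Selberg's bound $3/16$ \cite{Sel}, the first non-zero eigenvalue $\lambda_1$ for $j^*\mu_v$ satisfies $\lambda_1\gg1$. We have $|\mathcal K_t-V^{-1}|\ll e^{-\lambda_1(t-1)}$ for $t\ge1$. It remains to split the integral at $t=1+\lambda_1^{-1}\log V$.

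Let $v\mid p$. By \cite[Chapter 13]{KM}, the support $\Sigma$ of $j^*\mu_v$ corresponds to the Igusa components. These are indexed by the cyclic subgroups $\Gamma\subset(\Z/p^3\Z)^2$ of order $p^3$, and the cusps reduce to smooth points. By the minimum principle it suffices to bound $g_v$ on $\Sigma\times\Sigma$.

Consider the modular unit $u_\Gamma=\Delta(E/\Gamma)/\Delta(E/p\Gamma)$, where the differentials correspond under pull-back. Evaluate it on the Tate curve at a cusp of the component $\Gamma'$, where $\Gamma'=\mu_{p^3}$, and let $|\Gamma\cap\Gamma'|=p^r$. If $r=3$, its $q$-expansion has Gauss norm $p^{-12}$. If $r<3$, it has Gauss norm $1$ and order $-(p-1)p^{2r-3}$ in $q$. The widths of the cusps on $\Gamma'$ add up to $V/|\Sigma|$. Now $\log|u_\Gamma|_v+g_v({\rm div}\,u_\Gamma,\cdot)$ is constant. So the matrix $g_v|_{\Sigma\times\Sigma}$ inverts, on functions of mean zero, the Laplacian of the complete graph on $\Sigma$ with weights
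\[
c_r=\frac{(p-1)p^{2r-3}V}{12|\Sigma|\log p}\asymp\frac{p^{2r+4}}{\log p}\qquad(r=0,1,2).
\]
For $0\le r\le3$, let $\Pi_r$ be the average over congruence classes modulo $p^r$. These classes have $n_r\asymp p^{3-r}$ elements. With $c_{-1}=0$, the Laplacian is $\sum_{r\le2}(c_r-c_{r-1})n_r(1-\Pi_r)$. Its eigenvalue on the image of $\Pi_{r+1}-\Pi_r$ is at least $c_rn_r$. So the entries of its inverse are at least $-\sum_{r\le2}(c_rn_r^2)^{-1}\ge-O(p^{-10}\log p)$.
\end{proof}

\begin{lem}\label{diagonal}
If $U$ is of type I, II or III and $j(x)\ne0,1728,\infty$, then $\la x,x\ra\ge h(x)/7-O(\log p)$.
\end{lem}

\begin{proof}
The group $U\cap\SL_2$ is a pro-$p$ group, and its unipotent elements lie in $1+pM$. So every point above $a=0,1728,\infty$ has ramification index at least $e_a=3,2,p$ respectively. Let $y$ run over the points other than $x$ in the fibre of $x$. We claim that
\begin{equation}\label{adj}
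\sum_yg_v(x,y)\ge\sum_a(1-e_a^{-1})\,g_v^0(j(x),a)-C_v,
\end{equation}
with $C_v=0$ for $v\nmid p\infty$ and $C_v\ll\log p$ otherwise. Since $\la x,x\ra=-\sum_y\la x,y\ra$, formula \eqref{neron} then gives $\la x,x\ra\ge(\frac{13}6-\frac1p-2)h(x)-O(\log p)$, as required.

For $v\nmid p\infty$, Weierstrass preparation on the residue disc of $x$ shows that the left side of \eqref{adj} is the valuation of the different of $j$ at $x$. This is at least the intersection of $x$ with the closure of the generic ramification divisor, which gives \eqref{adj}.

For $v\mid p\infty$, Lemma \ref{mumford} gives \eqref{adj} unless $j(x)$ lies in the open disc of radius $p^{-20}$ about some $a$. The preimage of such a disc is a union of discs, on each of which $j$ is $t\mapsto t^e$ in suitable coordinates. This is clear for $v\mid\infty$. For $v\mid p$ and $a=\infty$ it follows from the Tate curve. For $a=0,1728$ it follows from Hensel's lemma, since the $p^3$-torsion of $y^2=x^3+sx+1$ and of $y^2=x^3+x+s$ is constant on $|s|<p^{-6}$. Scale the disc containing $x$ to radius $1$. By the minimum principle and Lemma \ref{mumford}, $g_v$ is at least the Green function of this disc minus $O(V^{-1}\log p)$. So the points $\zeta t(x)$, with $\zeta^e=1\ne\zeta$, contribute at least $-(e-1)\log|t(x)|-O(\log p)$. The other points contribute at least $-O(\log p)$. This gives \eqref{adj}.
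\end{proof}

\section{Sums of Hecke translates}

Let $\mathcal Y$ be the set of elliptic curves over $\overline\Q$ up to isogeny, with a basis of the rational adelic Tate module. The group $\GL_2(\A_f)$ acts on the right, and $\Q^\times$ acts trivially. Put $\UU=U\times\prod_{\ell\ne p}\GL_2(\Z_\ell)$. Then $\mathcal Y/\UU$ is the set of non-cuspidal points of $X_U$. We give $\GL_2(\widehat\Z)$ volume $1$ and put $N(g)=|\det g|^{-1}\in\Q_{>0}$. The element $g$ raises the Weil pairing of the basis to the power $\det g/N(g)$.

For $x,y\in\mathcal Y$ we define three kernels:
\begin{itemize}
\item $B(x,y)=\la x,y\ra/\vol\,\UU$;
\item $\varepsilon(x,y)=[\Z_p^\times:\det U]$ if $x,y$ lie on the same component of $X_U$, and $0$ otherwise;
\item $\delta(x,y)=1/\vol\,\UU$ if $x=y$ on $X_U$, and $0$ otherwise.
\end{itemize}
Lemma \ref{mumford} gives $B\le B^\sharp$, where
\begin{equation}\label{sharp}
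B^\sharp(x,y)=2\bigl(h(x)+h(y)+C_1\log p\bigr)\,\varepsilon(x,y)+\la y,y\ra\,\delta(x,y).
\end{equation}
For a kernel $F$, a Schwartz function $\Phi$ on $M_2(\A_f)$ and $X>0$, put
\[
F_{x,y}(\Phi,X)=\int_{\GL_2(\A_f)}\Phi(g)\,e^{-2\pi N(g)/X}F(xg,y)\,dg .
\]
Define $F^\vee_{x,y}$ in the same way, with $F(xg^{-1},y)$. The Fourier transform $\widehat\Phi$ is taken for the trace form, with $M_2(\widehat\Z)$ self-dual. A function on $M_2(\Q_p)$ is always multiplied by the characteristic function of $\prod_{\ell\ne p}M_2(\Z_\ell)$.

\begin{lem}\label{FE}
\begin{enumerate}
\item $B_{x,y}(\Phi,X)+X^2B^\vee_{x,y}(\widehat\Phi,1/X)=0$.
\item If $\Phi,\widehat\Phi\ge0$, then $\varepsilon_{x,y}(\Phi,X)+X^2\varepsilon^\vee_{x,y}(\widehat\Phi,1/X)\le(\Phi(0)+X^2\widehat\Phi(0))/24$.
\item If $D$ is a divisor on $X_U$ defined over $\Q$, then
\[
\int\Phi(g)\frac{e^{-2\pi N(g)/X}}{N(g)}B(xg,D)\,dg=\int\widehat\Phi(g)\frac{e^{-2\pi N(g)X}}{N(g)}B(xg^{-1},D)\,dg .
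\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal M$ be the direct limit, over all levels, of the spaces $J(\overline\Q)\otimes\mathbb C$. At each level the Hecke algebra acts through ${\rm End}(J)\otimes\mathbb C$, which acts faithfully on $H^1$ of the curve. So $\mathcal M$ is a sum of finite parts of cuspidal representations $\pi$ of weight $2$. It is unitary for the height pairing multiplied by the volume of the level. The function $\varphi(g)=B(xg,y)$ is the value of a linear form on the $g$-translate of the class of $y$. Since $\Phi$ is invariant under an open subgroup, we may treat $\varphi$ as a finite sum of matrix coefficients. Put
\[
\Lambda(s)=(2\pi)^{-s}\Gamma(s)\int\Phi(g)\varphi(g)N(g)^{-s}dg ,
\]
and define $\Lambda^\vee$ in the same way with $\widehat\Phi(g)\varphi(g^{-1})$. By \cite[Theorem 3.3]{GJ}, the contribution of $\pi$ to the integral is $L(\pi,s-\frac12)$ times a Dirichlet polynomial. The local functional equations given there, together with the global one, yield
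\begin{equation}\label{fe}
\Lambda(s)=-\Lambda^\vee(2-s).
\end{equation}
The sign is the archimedean root number $i^2$. Mellin inversion gives part 1.

Suppose that $\pi$ occurs in the subrepresentation generated by $D$, which consists of rational classes. Taking a new vector, we see that the newform $f$ of $\pi$, or its complex conjugate, occurs in $J_1(N_f)(\Q)\otimes\mathbb C$. Kato \cite[Corollary 14.3]{Kat} proved that $A_f(\Q)$ is finite if $L(f,1)\ne0$. So $L(\pi,\frac12)=0$, and $\Lambda(1)=\int_0^\infty B_{x,D}(\Phi,t)\,t^{-2}dt$ vanishes. Splitting this integral at $X$ and using part 1, we get part 3.

The function $\varepsilon(xg,y)$ is a combination of the characters $\chi(\det g/N(g))$, in which the trivial character has coefficient $1$. For such a character the $L$-function is $L(\chi,s)L(\chi,s-1)$, up to inverting $\chi$. By the duplication formula, \eqref{fe} holds again, for either parity of $\chi$. There are poles only if $\chi=1$. The residues at $s=2$ and $s=0$ are $\widehat\Phi(0)/24$ and $\Phi(0)/24$. The residue at $s=1$ is $\zeta(0)/2\pi<0$ times the value of the Dirichlet polynomial. This value is non-negative, because the local integrals converge for $s>1$ and $\Phi\ge0$. Mellin inversion gives part 2.
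\end{proof}

Let $x,y$ be non-CM. Put $\iota=1$ if their curves are isogenous, and $\iota=0$ otherwise. If $\iota=0$, then $\delta_{x,y}=\delta_{x,y}^\vee=0$. If $y=xg_0$, then
\begin{equation}\label{delta}
\delta_{x,y}(\Phi,X)=\mathop{\rm avg}_{u\in\UU}\sum_{r\in\Q^\times}\Phi(rg_0u)\,e^{-2\pi r^2N(g_0)/X},
\end{equation}
and similarly for $\delta^\vee$. Suppose that $\Phi\ge0$ is supported on a lattice whose invertible elements satisfy $N(g)\ge N_0$. The relevant $r$ lie in a cyclic group, so
\begin{equation}\label{delta2}
\delta_{x,y}(\Phi,X)+\delta^\vee_{x,y}(\Phi,X)\ll\iota\,\|\Phi\|_\infty\sqrt{X/N_0}.
\end{equation}

\begin{lem}\label{key}
Let $x,y$ be non-CM and let $H\gg h(x)+h(y)+\la y,y\ra+\log p$. Let $L$ be a lattice with $p^3M\subseteq L\subseteq M$ and $[M:L]=Q^2$, and suppose that $N(g)\ge1/q$ on $L^*$. Let $K$ be a positive integer, at most the order of $1$ in $M/L$, and put $\Phi_K=\sum_{|a|<K}(1-|a|/K)\,1_{a+L}$. Then, for $X\ge1$,
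\begin{multline*}
|B|_{x,y}(\Phi_K,X)+X^2|B|^\vee_{x,y}(\widehat\Phi_K,1/X)\\
\ll(H+\log X)\Bigl(1+\frac{KX^2}{Q^2}+\iota\frac{KX^{3/2}\sqrt q}{Q^2}+\delta_{x,y}(\Phi_K,X)\Bigr).
\end{multline*}
If $K\ge2$ and $Y\ge1$, then
\[
|B|_{x,y}(1_{1+L},Y)\ll(H+\log Y)\Bigl(\frac1K+\frac{K^4Y^2}{Q^2}+\iota\frac{K^3Y^{3/2}\sqrt q}{Q^2}+\frac{\delta_{x,y}(\Phi_K,K^2Y)}K\Bigr).
\]
\end{lem}

\begin{proof}
The function $\widehat\Phi_K$ is $Q^{-2}1_{L^*}$ times a Fej\'er kernel in the trace. So $0\le\widehat\Phi_K\le KQ^{-2}$ and $0\le\Phi_K\le\Phi_K(0)=1$. We have $|B|\le2B^\sharp-B$, and the contribution of $B$ is zero by part 1 of Lemma \ref{FE}. It remains to bound that of $B^\sharp$. On the supports, $h(xg^{\pm1})\ll H+\log(2+N(g))$, by the variation of the Faltings height under isogeny. Halving the rate of decay of the exponentials, we can replace this factor by $H+\log X$. Now apply part 2 of Lemma \ref{FE} at $2X$ and at $X/2$, and apply \eqref{delta2} to $\delta^\vee$. This proves the first bound.

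For $1\le a\le K/2$ we have $a(1+L)\subseteq a+L$ and $x(ag)=xg$. Hence $|B|_{x,y}(1_{a+L},K^2Y)\ge|B|_{x,y}(1_{1+L},Y)$. Sum over $a$ and use the first bound with $X=K^2Y$.
\end{proof}

\section{The main Proposition}\label{secmain}

We prove Proposition \ref{proC}. Suppose that $\E/k$ is a counterexample, with $c<1$ small. After a $k$-isogeny, $G\subseteq U$ in a basis of $T_p\E$, and part 2 of Lemma \ref{elkies} holds. We obtain $x\in\mathcal Y$ whose image in $X_U$ is $k$-rational. Let $D$ be the sum of the distinct conjugates of this point. Its degree $|D|\le cp^{3/2}$ is spread equally over the components. Exactly $S=|D|/d_0$ points of $D$ carry a curve isogenous to $\E$, so $S\le c\sqrt p$ in types II and III. Put
\[
H=h(x)+\la x,x\ra+\log p,\qquad m=\begin{cases}1&\text{in types I and II,}\\ p&\text{in type III.}\end{cases}
\]
Then $\vol\,\UU\asymp1/(mp^4)$. For the lattice $L$ of the type we have $Q=mp^2$, and we can take $q=p^2,p^3,p^4$ in types I, II, III.

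Hecke indices will be prime to $p$. Let $T_nx=\sum xg$, where $g$ is trivial at $p$ and runs over the integral matrices with $N(g)=n$, modulo $\UU$. Put
\[
b_n=\la T_nx,D\ra=\la T_nD,D\ra/|D| .
\]
Let $T$ be a non-negative combination of operators $T_n$ with $n\le N$, possibly composed with diamond operators. Let $\kappa(T)$ be the total multiplicity of the points of $D$ in $Tx$. By Galois symmetry, $TD-\kappa(T)D$ is effective and disjoint from $D$. So \eqref{sharp} gives
\begin{equation}\label{upper}
\la Tx,D\ra\le\kappa(T)\,b_1+O\Bigl(\frac{(H+\log N)\deg T}{mp^{5/2}}\Bigr).
\end{equation}
By Lemma \ref{elkies}, with or without a diamond operator,
\begin{equation}\label{kappa}
\kappa(T_n)\le1,\quad\text{and}\quad\kappa(T_n)=0\ \text{ unless $n=ws^2$ with $w\in W$, $s\in\Z$.}
\end{equation}

\subsection{A lower bound for the height of $D$}

\begin{lem}\label{lower}
If $c$ is small enough, then $b_1\gg H/(\log p)^4$.
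\end{lem}

\begin{proof}
Suppose first that $H\le(\log p)^2$. There is a prime $\ell\ll(\log p)^2$ outside $W$. Then $T_\ell^tD$ is disjoint from $D$. The reduction of $D$ modulo $\ell$ is stable under Frobenius. By the Eichler--Shimura relation it is contained in the reduction of $T_\ell^tD$. So the intersection number of the two divisors at $\ell$ is at least $|D|\log\ell$, and Lemma \ref{mumford} gives $b_\ell\le-\log\ell+o(1)$. As $|b_\ell|\le(\ell+1)b_1$, we get $b_1\gg(\log p)^{-2}$.

Suppose now that $H>(\log p)^2$. Then $\la x,x\ra\ge H/9$ by Lemma \ref{diagonal}. It suffices to show that $\sum|\la x,y\ra|\ll cH$, where $y\ne x$ runs over the points of $D$ on the component of $x$.

In type III with $\tr L\not\subseteq p^2\Z_p$, put $L_0=\{A\in\PP^3:\tr A\in p^3\Z_p\}$. This lattice has $Q=p^4$ and $q=p^6$, and $1$ has order $p^3$ modulo $L_0$. In all other cases put $L_0=L$. From $\det(1+A)=1+\tr A+\det A$ we see that the group $U_0=1+L_0$ satisfies $U_0\cap\SL_2=U\cap\SL_2$. Lift each $y$ to $\mathcal Y$ so that it has the same Weil pairing as $x$. Then $\la x,y\ra$ can be computed on $X_{U_0}$. Lemma \ref{key}, at level $U_0$ and with $Y=1$, gives
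\begin{equation}\label{pair}
|\la x,y\ra|\ll H\Bigl(\frac1K+\frac{K^4}{Q^2}+\iota\frac{K^3}Q+\frac{\delta_{x,y}(\Phi_K,K^2)}K\Bigr),
\end{equation}
since $q\le Q^2$ in every case.

Take $K=\lfloor\sqrt p\rfloor$. We claim that $\delta_{x,y}(\Phi_K,K^2)\ll1$. In \eqref{delta} we have $\det g_0=N(g_0)$. Fix $u\in\UU_0$, and consider the pairs $(a,r)\in\Z\times\Q$ such that $g=rg_0u$ is integral and $g_p\in a+L_0$. They form a plane lattice, on which $N(g)\equiv\det g_p\equiv a^2\bmod p$. Suppose that a non-zero pair has $a^2+r^2N(g_0)<p$. Then $N(g)=a^2$ and $p\nmid a$. By Lemma \ref{elkies} this forces $g\in a\UU_0$, that is, $y=x$. So the form $a^2+r^2N(g_0)$ has minimum at least $p$ on the lattice, and the claim follows. Hence $|\la x,y\ra|\ll H/\sqrt p$ for every $y$.

If $L_0=L$, the curve $X_U$ has at least $p-1$ components. So there are $O(c\sqrt p)$ points $y$, and we are done. Otherwise, at most $S\le c\sqrt p$ points have $\iota=1$. For the others, \eqref{pair} with $K=\lfloor p^{8/5}\rfloor$ gives $|\la x,y\ra|\ll Hp^{-8/5}$, which is enough.
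\end{proof}

\subsection{The mollified first moment}

Put
\[
z=p^{0.49},\qquad Y_0=p^{1.21},\qquad X_0=mp^{2.49}.
\]
Let $\gamma_n=0$ if $n$ has a prime factor at most $z_0$. Otherwise let $\gamma_n=1-\#\{\ell\mid n:\ell\le z\}$. Then $\gamma_n=\sum_{r\mid n}\lambda_r$, where $|\lambda_r|\le1$ and $\lambda_r$ is supported on squarefree $r\le zp^{o(1)}$.

\begin{lem}\label{moment}
We have $\sum_n\gamma_nb_ne^{-2\pi n/X_0}/n\ll Hp^{-0.01+o(1)}$.
\end{lem}

\begin{proof}
Put $b(g)={\rm avg}_{u\in\UU}B(xug,D)$. Hecke correspondences are defined over $\Q$, so $b$ is a positive multiple of the diagonal matrix coefficient of $D$ in $\mathcal M$. In particular $|b|\le b(1)\ll p^5H$. Let $\varphi_\ell$ be the characteristic function of $\{g\in M_2(\Z_\ell):\ell\mid\det g\}$, and put $\Phi=1_U\sum_r\lambda_r\prod_{\ell\mid r}\varphi_\ell$. By part 3 of Lemma \ref{FE}, our sum equals
\begin{equation}\label{dual}
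\int\widehat\Phi(g)\,\frac{e^{-2\pi N(g)X_0}}{N(g)}\,b(g^{-1})\,dg .
\end{equation}
We have $|\widehat{1_U}|\le\Psi$, where $\Psi=p^{-4}1_{L^*}$ in types I and II, and $\Psi=p^{-6}\sum_{\omega\in\Omega}1_{(\omega L)^*}$ in type III. A Gauss sum computation gives
\[
\widehat\varphi_\ell(g)=\ell^{-1}1_{M_2(\Z_\ell)}(g)+\ell^{-2}\varphi_\ell(\ell g)-\ell^{-3}1_{M_2(\Z_\ell)}(\ell g).
\]
Write $r=r_1r_2r_3$ according to these three terms, and replace $g$ by $g/(r_2r_3)$. This changes neither $b$ nor $\Psi$. The coefficient becomes $1/(r_1r_3)$, and $r_2$ must divide the prime-to-$p$ part of $N(g)$. For $t\le1$ put
\[
\beta(t)=\int_{N(g)\le t}\Psi(g)\,|b(g^{-1})|\,dg ,
\]
which is zero for $t<1/q$. With $t_0=z^2p^{o(1)}/X_0<1/p$, we see that \eqref{dual} is
\[
\ll p^{o(1)}\sum_t\frac{\beta(t)}t\,e^{-\pi t/t_0}+Hp^{-1},
\]
where $t\le1$ runs over the powers of $2$. The last term covers $N(g)>1$. Since $mp^{3/2}t_0=p^{-0.01+o(1)}$, it suffices to prove that
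\begin{equation}\label{beta}
\beta(t)/t\ll H\bigl(mp^{3/2}t+p^{-1/6+o(1)}\bigr).
\end{equation}

The function $\Psi$ is bi-invariant under a group $U'\supseteq U$. In types I, II, III we take $U'=M^\times$, $(\Z_p+\PP)^\times$, $\I^\times$. As $b$ is positive definite, its average over any double coset of $\UU'$ is at least $-{\rm avg}_{\UU'}b$. By \eqref{sharp}, ${\rm avg}_{\UU'}b\ll H(|D|+S/\vol\,\UU')$. Counting sublattices gives $\int_{N(g)\le t}\Psi\,dg\ll mt^2$. Now use $|b|=2\max(b,0)-b$, and bound the first term by \eqref{sharp} and \eqref{delta2}. For $t\ge1/q$ we get
\[
\beta(t)/t\ll H\bigl(mt\,(p^{3/2}+S/\vol\,\UU')+S\|\Psi\|_\infty q\bigr).
\]
In every type $S\|\Psi\|_\infty q\le p^{-1/2}$. Moreover $S/\vol\,\UU'$ is $O(p^{3/2})$ in types I and III, and $O(p^{5/2})$ in type II. This proves \eqref{beta}, except in type II with $t>p^{-8/3}$.

In type II apply Lemma \ref{key} with $K=1$ and $X=1/t$, so that $\widehat\Phi_1=\Psi$. On $L$ we have $N(g)\ge p$. For $t\ge p^{-2}$ we obtain
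\[
\beta(t)\ll Ht^2(|D|+S\sqrt p)\ll Hp^{3/2}t^2 .
\]
For $p^{-8/3}<t<p^{-2}$, multiply $g$ by the positive integers $a\le(p^2t)^{-1/2}$. Each element of the support with $N(g)\le p^{-2}$ is obtained in at most $p^{o(1)}$ ways, by the divisor bound. Hence $\beta(t)\ll p^{1+o(1)}\sqrt t\,\beta(p^{-2})\ll Hp^{-3/2+o(1)}\sqrt t$, which gives \eqref{beta}.
\end{proof}

\begin{lem}\label{tail}
We have $\sum_{n>Y_0}|b_n|e^{-2\pi n/X_0}/n\ll Hp^{-1/160}$.
\end{lem}

\begin{proof}
Let $Y\ge Y_0$. We have $\sum_{n\le Y}|b_n|\ll\sum_{y\in D}|B|_{x,y}(1_U,Y)$. We cover $U$ by at most $m'$ sets $\omega(1+L')$, in one of two ways.
\begin{itemize}
\item Take $m'=1$ and $\omega=1$, with $L'=L$ in types I and II, and $L'=\PP^2+\Z_pe_{22}$ in type III.
\item In type III, take $m'=p$, $\omega\in\Omega$ and $L'=L$.
\end{itemize}
The lattice $L'$ has $Q=m'p^2$. We can take $q=Q$ in type I and $q=pQ$ otherwise, so $S\sqrt q\le p^{3/2}\sqrt Q$. Put $K=2+\lfloor(Q/Y)^{3/8}\rfloor<p/2$ and $X=K^2Y$. We claim that
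\[
\sum_\omega\sum_{y\in D}\delta_{x\omega,y}(\Phi_K,X)\ll\sqrt{pX}.
\]
In types II and III we have $\sum_\omega\Phi_K(\omega^{-1}g)\le1_M(g)+p\,1_{pM}(g)$. By \eqref{delta2}, each of the $S\le\sqrt p$ relevant points contributes $O(\sqrt X)$. In type I, the term $a=0$ of $\Phi_K$ contributes $O(|D|\sqrt X/p)$, by \eqref{delta2}. Each of the other $O(p^{0.3})$ terms contributes $O(\sum_{w\in W}\sqrt{X/w})$, by \eqref{kappa}. The claim follows from \eqref{W}.

Lemma \ref{key}, applied to the pairs $(x\omega,y)$, now gives
\begin{align*}
\frac1Y\sum_{n\le Y}|b_n|&\ll(H+\log Y)\Bigl(m'p^{3/2}\Bigl(\frac1{KY}+\frac{K^4Y}{Q^2}+\frac{K^3Y^{1/2}}{Q^{3/2}}\Bigr)+\sqrt{\frac pY}\Bigr)\\
&\ll(H+\log Y)\Bigl(\Bigl(\frac{m'p^{6/5}}Y\Bigr)^{5/8}+\frac Y{m'p^{5/2}}+\sqrt{\frac pY}\Bigr).
\end{align*}
Use $m'=1$ for $Y\le p^{2.4}$ and $m'=m$ beyond, and sum over dyadic ranges.
\end{proof}

\noindent{\bf Conclusion of the proof of Proposition \ref{proC}.}
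By Lemma \ref{lower}, the sums in Lemmas \ref{moment} and \ref{tail} are $o(b_1)$. We bound the first one from below. Its term $n=1$ is $(1-o(1))b_1$.

Consider the terms with $\gamma_n<0$. Here $n>1$ has no prime factor up to $z_0$, and $|\gamma_n|\le\tau(n)$. By \eqref{upper}, \eqref{kappa} and \eqref{W}, their sum is at least
\[
-o(b_1)-Hp^{o(1)}X_0/(mp^{5/2})=-o(b_1).
\]

The remaining terms have $\gamma_n=1$, and all prime factors of $n$ exceed $z$. Those with $n>Y_0$ contribute $o(b_1)$. Let $\mathcal R$ be the set of those with $1<n\le Y_0$. They contribute $\la Rx,D\ra$, where $R=\sum_{n\in\mathcal R}e^{-2\pi n/X_0}T_n/n$. As $z^3>Y_0$, each $n\in\mathcal R$ has one or two prime factors. By Mertens' theorem,
\[
\sum_{n\in\mathcal R}\frac1n\le\log\frac{121}{49}+\frac12\Bigl(\log\frac{72}{49}\Bigr)^2+o(1)<0.979 .
\]
Up to diamond operators, $T_n^tT_{n'}=\sum_{r\mid(n,n')}rT_{nn'/r^2}$. The terms with $n=n'=r$ contribute less than $0.979$ to $\kappa(R^tR)$. By \eqref{kappa}, any other term that contributes has $nn'/r^2=ws^2>z$, and weight at most $1/(rws^2)$. Each triple $(r,w,s)$ arises from $O(1)$ pairs $(n,n')$, and $r\in\mathcal R\cup\{1\}$. So these terms add up to $O(z^{-1/2}\sum_{w\in W}w^{-1/2})=o(1)$.

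Since $\deg R\ll Y_0$, inequality \eqref{upper} gives
\[
\la RD,RD\ra/|D|=\la R^tRx,D\ra\le(0.979+o(1))\,b_1+O(Hp^{-0.08})\le0.98\,b_1 .
\]
By the Cauchy--Schwarz inequality, $|\la Rx,D\ra|\le0.99\,b_1$. Therefore the sum in Lemma \ref{moment} is at least $(0.01-o(1))\,b_1$. As $b_1>0$, this is a contradiction. \qed

\section{An example}

We show that the exception in part 1 of the Main Theorem cannot be removed. The curves are those of Creutz and Lu. Let $p\equiv3\bmod4$ be a prime greater than $3$, and let $h_p$ be the class number of $\Q(\sqrt{-p})$. By \cite[Theorem 1.1]{CL}, there is an elliptic curve $\E$ with CM by the ring of integers of $\Q(\sqrt{-p})$, defined over an extension $k$ of $\Q(j(\E))$ of degree $(p-1)/2$, such that $H^1_{\rm loc}(G_2,\E[p^2])\ne0$. By the class number formula,
\[
d=\frac{p-1}2\,h_p<\frac{L(1,\chi_{-p})}{2\pi}\,p^{3/2}.
\]
By \cite{BCE}, the values $L(1,\chi_{-p})$ come arbitrarily close to $0$ along these primes. So, for every constant $C$, there are curves with $p>Cd^{2/3}$ and non-trivial local cohomology. Thus Theorem \ref{bound} cannot be obtained from the vanishing of the local cohomology alone. By part 2 of the Main Theorem, once $C$ is large these curves nevertheless satisfy the local-global principle for all powers of $p$.

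\end{document}
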